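\documentclass{amsart}
\usepackage{amssymb,enumerate}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\cHom}{\mathop{\mathcal{H}om}\nolimits}
\newcommand{\Sy}{\mathbf S}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\pD}{{}^{\mathrm p}\!D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
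\newtheorem{pro}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[dfn]{Remark}
\newtheorem{sit}[dfn]{}
\newtheorem{exa}[dfn]{Example}

\begin{document}

\title[Degeneracy loci of ample maps]{Degeneracy loci of ample maps over local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the expected bounds for the dimension and the connectedness of the degeneracy loci of an ample map of finite modules over a noetherian local ring of arbitrary characteristic, and we sharpen them in terms of the generic rank. This answers two questions of Flenner and Ulrich. As applications we prove the conjecture of Eisenbud, Huneke and Ulrich on the heights of ideals of minors of a symmetric matrix, and the conjecture of Fulton and Lazarsfeld on the connectedness of symmetric degeneracy loci, including the case of odd rank.
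\end{abstract}

\maketitle

\section{Introduction}

Let $f:M\to N$ be a map of finite modules, of ranks $m$ and $n$, over a noetherian local ring $(A,\fm)$. Its degeneracy locus $D_t(f)$ is the zero set of the determinantal ideal $I_{t+1}(f)$, see \ref{types}. This paper is about conditions on $f$ which force $D_t(f)$ to be
\begin{enumerate}[(I)]
\item as large, and
\item as well connected
\end{enumerate}
as the case of a generic matrix predicts.

For matrices, (I) is settled by the bound $(m-t)(n-t)$ of Eagon and Northcott \cite{EN} for the height of $I_{t+1}(f)$. Bruns \cite{Br} showed that one may subtract $(m-k)(n-k)$ from it if $I_{k+1}(f)=0$. Eisenbud, Huneke and Ulrich \cite[Problem 1]{EHU} conjectured the analogue of this refinement for symmetric matrices, and proved two extreme cases of it over regular rings. For modules that are not free a hypothesis on $f$ is needed, as it is already in the generalized principal ideal theorem \cite{EE,Br}.

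The study of (II) starts with Grothendieck's connectedness theorem \cite[Exp.~XIII]{SGA}, which F.~Steffen extended to determinantal ideals in characteristic $0$ (see \cite[Section 1]{FU}). Flenner and Ulrich \cite{FU} proved the expected bounds in (I) and (II) for maps of modules under either of two assumptions: $f\in\fm\Hom(M,N)$, or $A$ has characteristic $p$ and $f$ is $p$-ample. They also introduced a weaker condition, \emph{ampleness}, which is the local counterpart of ampleness of vector bundles. In \cite[Remark 4.6]{FU} they ask whether ampleness suffices, in any characteristic, and whether the refined bounds of Bruns hold in their setting.

We answer both questions affirmatively (Theorems \ref{main} and \ref{refined}). Let $t\le k\le\min\{m,n\}$ and
$$\tau:=(m-t)(n-t)-(m-k)(n-k).$$
\emph{Suppose that $f$ is ample and $I_{k+1}(f)=0$. If $M$ and $N$ are free of ranks $m$ and $n$ at some prime $\fq$ with $\dim A/\fq=\dim A$, then $\dim D_t(f)\ge\dim A-\tau$. If they are so at all primes $\ne\fm$ and $\hat A$ is connected in dimension $d$, then $D_t(f)$ is connected in dimension $d-\tau$.} Mixed characteristic is allowed. There are parallel statements for symmetric and alternating maps, and they imply the conjecture of Eisenbud, Huneke and Ulrich (Corollary \ref{ehu}). The unrefined bounds hold for arbitrary cones in place of determinantal ones (Theorems \ref{conedim} and \ref{conecon}).

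In projective geometry the model for these results is the theorem of Fulton and Lazarsfeld \cite{FL1} on maps $\cM\to\cN$ with $\cHom(\cM,\cN)$ ample. They conjectured the corresponding connectedness statement for symmetric and alternating maps. Tu \cite{Tu} proved it for even $t$ over $\mathbb C$, and Lodh \cite{Lo} extended the theorems of \cite{FL1,Tu} to positive characteristic. For odd $t$, Harris and Tu \cite{HT} need a stronger hypothesis on the dimension than the conjectured one, and we know of no later improvement. We obtain the full conjecture over any field from the following statement (Theorem \ref{proj}): \emph{a section of an ample vector bundle of rank $r$ meets every irreducible cone of dimension $>r$ in a connected set.} That the intersection is not empty goes back to \cite{FL2}.

The idea of applying Artin's vanishing theorem to an auxiliary affine variety is taken from \cite{FL1}. Lowering the rank one step at a time is due to Lazarsfeld \cite{La}. Ilic and Landsberg \cite{IL} and Graham \cite{Gr1,Gr2} adapted this to prove nonemptiness of symmetric and alternating degeneracy loci on complex projective varieties, and $2$-torsion enters for odd ranks already in \cite{Gr1}. We add three things. The first is an affine scheme that detects the intersection with an arbitrary cone. The second is the observation that an ample element yields affine schemes with empty closed fibre, to which Gabber's form of Artin's theorem \cite{ILO} applies. The third is a way to handle modules that are only generically free, by proving that a restriction map vanishes where the cohomology group itself need not.

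We write $M^\vee$ for the dual and $\Sy(M)$ for the symmetric algebra of $M$, and we set $\dim\emptyset=-1$. A noetherian scheme $Y$ is \emph{connected in dimension $d$} if $\dim Y>d$ and no closed subset of dimension $<d$ disconnects it. For $d\ge0$ this means that the irreducible components of $Y$ have dimension $>d$, and that any two of them are joined by a chain of components whose consecutive intersections have dimension $\ge d$. For the spectrum of a local ring and $d\le0$ it just means $\dim Y>d$. The property descends from $\hat A/J\hat A$ to $A/J$. Vector bundles are identified with their total spaces, and a \emph{cone} is a closed subset that is stable under scalar multiplication.

\section{Ample elements and positive sections}

In this section we recall the notion of ampleness over a noetherian local ring $(A,\fm)$. We then translate it into a geometric condition which is stable under pullback and also covers the projective case.

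\begin{dfn}
An element $f$ of a finite $A$-module $H$ is \emph{ample} if, for some $\nu\ge1$, the image of $f^\nu$ in $(\Sy^\nu H)^{\vee\vee}$ lies in $\fm(\Sy^\nu H)^{\vee\vee}$.
\end{dfn}

Multiplying by $f$ gives the same for all larger $\nu$. Thus $f$ is ample exactly when the pair $(Af,H)$ is ample in the sense of \cite[Definition 2.5]{FU}.

\begin{rem}\label{basic}
(1) Linear maps take ample elements to ample elements. In particular $\varphi(f)\in\fm$ for $f$ ample and $\varphi\in H^\vee$.

(2) Each of the two hypotheses of \cite[Theorems 4.2 and 4.4]{FU} implies ampleness. This is clear for $f\in\fm H$. In characteristic $p$, the pair $(Af,H)$ is $p$-ample if $f\otimes1$ maps into $\fm F^a(H)^{\vee\vee}$ for $a\gg0$, where $F$ is the Frobenius functor. It then suffices to apply the bidual of the linear map $F^a(H)\to\Sy^{p^a}H$, $h\otimes1\mapsto h^{p^a}$.
\end{rem}

\begin{sit}\label{setting}
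We will work over a base scheme $S$ of one of two kinds:
\begin{enumerate}
\item[(L)] $S=\Spec B$ for a complete noetherian local ring $(B,\fn)$;
\item[(P)] $S$ is projective over a field $K$.
\end{enumerate}
Let $\Sigma\subseteq S$ be a closed subset, nonempty in case (L). Put $U:=S\setminus\Sigma$ and let $\pi:X\to U$ be a proper morphism.

If $Y$ is of finite type over $S$ and $y\in Y$ lies over $s\in S$, we set
$$\delta(y):=\dim\overline{\{s\}}+\trdeg_{\kappa(s)}\kappa(y),\qquad \delta(Y):=\max_{y\in Y}\delta(y),$$
the closure being taken in $S$. As $S$ is universally catenary, $\delta$ drops by one under immediate specialization. In case (P) it is the usual dimension.

An $S$-scheme $W$ of finite type is called \emph{admissible} if $W$ is an affine scheme and, in case (L), its fibre over $\fn$ is empty.
\end{sit}

\begin{dfn}
A section $f$ of a vector bundle $\cH$ on $X$ is \emph{positive} if
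$$T(f):=\{\phi\in\cH^\vee\mid\phi(f)=1\}$$
admits an $S$-morphism to an admissible scheme.
\end{dfn}

Positivity is evidently preserved by pullback and by homomorphisms of vector bundles. It has the following two sources.

\begin{pro}\label{posproj}
In case {\rm(P)}, the pullback to $X$ of a global section $f$ of an ample vector bundle $\cH$ on $S$ is positive.
\end{pro}

\begin{proof}
Regard $f$ as a section of the ample line bundle $\cO(1)$ on $\Proj\Sy(\cH)$. The complement of its zero set is affine and equals $T(f)$.
\end{proof}

\begin{pro}\label{posloc}
In case {\rm(L)}, let $A\to B$ be a local homomorphism and let $X$ be integral, with generic point $\eta$ lying over $\fq\in\Spec A$. Let $H\times E\to A$ be a bilinear pairing of finite $A$-modules with $H_\fq$ free. Let $\cE$ be a locally free quotient of $E\otimes_A\cO_X$ such that, at $\eta$, the linear form given by any element of $H$ factors through $\cE$. Then every $f\in H$ defines a section of $\cE^\vee$, and this section is positive if $f$ is ample.
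\end{pro}

\begin{proof}
Choose a surjection $F^\vee\to E$ with $F$ finite free. It gives a linear map $\iota:H\to F$ and makes $\cH:=\cE^\vee$ a subbundle of $F\otimes\cO_X$. Since $X$ is integral, a section of a vector bundle lies in a subbundle as soon as it does so at $\eta$. Hence $\iota(f)$ is a section of $\cH$.

As $\Sy^\nu F$ is free, $\Sy^\nu\iota$ extends to a map $(\Sy^\nu H)^{\vee\vee}\to\Sy^\nu F$. At $\fq$ its source equals $\Sy^\nu H$, so by the same reasoning its image consists of sections of the subbundle $\Sy^\nu\cH$. For ample $f$ we therefore get
$$\iota(f)^\nu=\sum x_ig_i\qquad\text{with } x_i\in\fm,\ g_i\in H^0(X,\Sy^\nu\cH).$$
The $g_i$ are functions on $\cH^\vee$, and $\sum x_ig_i=1$ on $T(f)$. They define a morphism from $T(f)$ to the admissible scheme $\Spec B[z_1,\dots,z_s]/(1-\sum x_iz_i)$.
\end{proof}

\begin{sit}\label{nash}
Suitable quotients $\cE$ come from a standard construction. Let $U$ be integral with generic point over $\fq$, and let $E_1,\dots,E_s$ be finite $A$-modules that are free at $\fq$. Writing them as quotients of free modules gives a rational section of a product of Grassmannians over $U$. Its closure $X$ is integral, projective and birational over $U$, and it carries locally free quotients $\cE_j$ of $E_j\otimes\cO_X$. Over the open set where all $E_j$ are locally free we have $X=U$ and $\cE_j=E_j\otimes\cO_X$. We call $X$ the \emph{Nash transform} of $U$ for these modules.
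\end{sit}

\section{Main technical results}

\begin{sit}\label{coneset}
Let $E$ be a finite module over the noetherian local ring $(A,\fm)$, let $f\in E^\vee$ be ample, and let $I\subsetneq\Sy(E)$ be a homogeneous ideal. We denote by $I(f)$ the image of $I$ under the algebra map $\Sy(E)\to A$ extending $f$. By Remark \ref{basic}(1), $I(f)\subseteq\fm$. For $\fp\in\Spec A$ let $C(\fp)$ be the fibre of $\Spec\Sy(E)/I$ over $\fp$. Let $r\ge\tau\ge0$ be integers.
\end{sit}

The next two theorems extend \cite[Theorems 3.3, 3.9, 3.11 and 3.12]{FU} to ample elements.

\begin{thm}\label{conedim}
If $\fq$ is a prime such that $E_\fq$ is free of rank $r$ and $\dim C(\fq)=r-\tau$, then
$$\dim A/(\fq+I(f))\ge\dim A/\fq-\tau.$$
\end{thm}

\begin{thm}\label{conecon}
Let $\fa\subseteq\fm$ be an ideal such that, for all $\fp\notin V(\fa)$, the module $E_\fp$ is free of rank $r$ and $C(\fp)$ is geometrically irreducible of dimension $r-\tau$. Set $Z:=V(I(f)\hat A)$ and $\Sigma_0:=V(\fa\hat A)$, and assume that $\hat A$ is connected in dimension $d$.
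\begin{enumerate}[\rm(1)]
\item If $\fa=\fm$, then $Z$ is connected in dimension $d-\tau$.
\item If $\dim\Sigma_0<d-\tau$, then the closure of $Z\setminus\Sigma_0$ is connected in dimension $d-\tau$.
\item If $\Spec\hat A$ is irreducible and different from $\Sigma_0$, then there is a closed set $Z'$ with $Z\setminus\Sigma_0\subseteq Z'\subseteq Z$ which is connected in dimension $d-\tau$.
\end{enumerate}
\end{thm}

\begin{exa}\label{example}
One cannot always take $Z'=Z$ in (3), even for $f\in\fm E^\vee$. To see this we modify \cite[Example 3.7]{FU}. Let $A=K[[x_0,\dots,x_3,y]]$, $E=A^4/A(x_0,\dots,x_3)$ and $f=y\cdot(-x_1,x_0,-x_3,x_2)$, and let $I$ be generated by the forms of degree one. Then $d=4$ and $r=\tau=3$. The two components $V(y)$ and $V(x_0,\dots,x_3)$ of $Z$ meet only in the closed point, so $Z$ is not connected in dimension $1$.
\end{exa}

We will derive these theorems from geometric statements in the setting of \ref{setting}.

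\begin{sit}\label{Cb}
Fix an open subset $U^\circ\subseteq U$ over which $\pi:X\to U$ is finite. For any $S$-scheme $Y$ let $Y^\circ$ be the preimage of $U^\circ$. Given an integer $b$, we say that a noetherian $U$-scheme $Z$ \emph{satisfies} $(\mathrm C_b)$ if
\begin{enumerate}[(i)]
\item $Z\ne\emptyset$ in case $b\ge1$, and
\item $Z^\circ$ is contained in one connected component of $Z$ in case $b\ge2$.
\end{enumerate}
This property passes to the image of $Z$ under any $U$-morphism. For $U^\circ=U$, part (ii) says that $Z$ is connected.
\end{sit}

\begin{thm}\label{geomcone}
Let $f$ be a positive section of a vector bundle $\cH$ of rank $r$ on $X$, and let $C\subseteq\cH$ be an irreducible cone with $C^\circ\ne\emptyset$. Then $f^{-1}(C)$ satisfies $(\mathrm C_b)$ with $b=\delta(C)-\dim\Sigma-r$.
\end{thm}

\begin{thm}\label{geomrank}
Let $X$ be integral with $X^\circ\ne\emptyset$, and let $\cM,\cN,\cL$ be vector bundles on $X$ of ranks $m,n,1$. Let $f$ be a positive section of $\cH$ which has rank $\le k$ everywhere, where $k\ge1$ and one of the following holds:
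\begin{enumerate}[\rm(a)]
\item $\cH=\cHom(\cM,\cN)$, $k\le\min\{m,n\}$, and $\tau=m+n-2k+1$;
\item $\cH=\cHom(\Sy^2\cM,\cL)$, $k\le m$, $2$ is invertible on $S$, and $\tau=m-k+1$;
\item $\cH=\cHom(\Lambda^2\cM,\cL)$, $k\le m$, and $\tau=2(m-k)+1$.
\end{enumerate}
Then the locus where $f$ has rank $<k$ satisfies $(\mathrm C_b)$ with $b=\delta(X)-\dim\Sigma-\tau$.
\end{thm}

Before proving these we show how they imply Theorems \ref{conedim} and \ref{conecon}. The following lemma takes care of reducible schemes; compare \cite[Lemma 3.13]{FU}.

\begin{lem}\label{glue}
Let $\Sigma_0,Y,D$ be closed subsets of $S$ and $\tau\ge0$. Assume that $Y$ is connected in dimension $d$ and $\dim\Sigma_0<d-\tau$. Suppose that for all closed $\Sigma\supseteq\Sigma_0$ and all irreducible closed $Y'\subseteq Y$ the set $(Y'\cap D)\setminus\Sigma$ is nonempty if $\dim Y'-\dim\Sigma\ge\tau+1$, and connected if $\dim Y'-\dim\Sigma\ge\tau+2$. Then the closure $D'$ of $(Y\cap D)\setminus\Sigma_0$ is connected in dimension $d-\tau$.
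\end{lem}

\begin{proof}
The components $Y_i$ of $Y$ have dimension $\ge d+1$. If we had $\dim D'\le d-\tau$, the hypothesis for $\Sigma=\Sigma_0\cup D'$ would give a point of $Y\cap D$ outside $\Sigma$, which is absurd.

Now let $\Sigma_1$ be closed of dimension $<d-\tau$ and put $\Sigma:=\Sigma_0\cup\Sigma_1$. The sets $(Y_i\cap D)\setminus\Sigma$ are nonempty and connected, and two of them meet whenever $\dim Y_i\cap Y_j\ge d$. So their union $D'\setminus\Sigma$ is connected. It is dense in $D'\setminus\Sigma_1$, which is therefore connected too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conedim}]
Let $B$ be the quotient of $\hat A$ by a minimal prime of $\fq\hat A$ of maximal dimension, so that $\dim B=\dim A/\fq$. Put $S:=\Spec B$ and $\Sigma:=V(I(f)B)$. It suffices to show $\dim\Sigma\ge\dim B-\tau$, and we may assume $\Sigma\ne S$.

Let $X$ be the Nash transform of $U$ for $E$, and let $U^\circ$ be the open set where $E$ is locally free. By Proposition \ref{posloc}, $f$ is a positive section of $\cE^\vee=\Spec\Sy(\cE)$. Choose a component of maximal dimension of the generic fibre of $V(I)\subseteq\cE^\vee$. Its closure $C$ is an irreducible cone with $\delta(C)=\dim B+r-\tau$. As $C\subseteq V(I)$ and $I(f)$ has no zeros on $U$, we have $f^{-1}(C)=\emptyset$. Theorem \ref{geomcone} now gives $\delta(C)-\dim\Sigma-r\le0$, which is the required inequality.
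\end{proof}

\begin{proof}[Proof of Theorem \ref{conecon}]
We take $S:=\Spec\hat A$ and begin with (2). Let $\Sigma\supseteq\Sigma_0$ be closed, let $Y'\not\subseteq\Sigma$ be an integral closed subscheme of $S$, and set $X:=Y'\setminus\Sigma$ and $U^\circ:=U$. By Proposition \ref{posloc}, $f$ is a positive section of $E^\vee\otimes\cO_X$. Let $C$ be the cone defined by $I$ in this bundle. The closure of its generic fibre contains the zero section, so by semicontinuity all fibres of this closure have dimension $\ge r-\tau$. The fibres of $C$ are irreducible of dimension $r-\tau$, hence the closure is all of $C$. Thus $C$ is irreducible with $\delta(C)=\dim Y'+r-\tau$. By Theorem \ref{geomcone} the set $f^{-1}(C)=(Y'\cap Z)\setminus\Sigma$ satisfies $(\mathrm C_b)$ with $b=\dim Y'-\dim\Sigma-\tau$. Now apply Lemma \ref{glue} with $Y=S$.

For $d-\tau>0$, (1) is a special case of (2). For $d-\tau\le0$ it only asserts that $\dim Z>d-\tau$. This follows from Theorem \ref{conedim}, or is trivial if $\dim A=0$.

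For (3) put $a:=\dim A-\tau$. It is enough to treat $d=\dim A-1$, so that $d-\tau=a-1$. By Theorem \ref{conedim}, $\dim Z\ge a$. Hence we can take $Z'=Z$ if $a\le1$, and a component of $Z$ of maximal dimension if $Z\subseteq\Sigma_0$. Assume that we are in neither case. Over $S\setminus\Sigma_0$ the cone $V(I)$ is irreducible, as above, and $Z$ is locally cut out in it by $r$ equations. So every component of $Z$ not contained in $\Sigma_0$ has dimension $\ge a$.

Let $\Sigma$ be the union of the closed point and of those intersections of two distinct components of $Z$ which have dimension $\le a-2$. Let $X$ be the Nash transform of $U_{\rm red}$ for $E$, put $U^\circ:=U\setminus\Sigma_0$, and let $C\subseteq\cE^\vee$ be the closure of the generic fibre of $V(I)$. Then $f^{-1}(C)$ maps into $Z\setminus\Sigma$, and $f^{-1}(C)^\circ=Z\setminus(\Sigma\cup\Sigma_0)$. Theorem \ref{geomcone} applies with $b=a-\dim\Sigma\ge2$. It shows that $Z\setminus(\Sigma\cup\Sigma_0)$ lies in one connected component of $Z\setminus\Sigma$. Let $Z'$ be the closure of this connected component. It is a union of irreducible components of $Z$, including all those not contained in $\Sigma_0$. Any two of them are joined by a chain in which consecutive members meet outside $\Sigma$, and so in dimension $\ge a-1$. It follows that $Z'$ is connected in dimension $a-1$.
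\end{proof}

We turn to the proofs of Theorems \ref{geomcone} and \ref{geomrank}, which use \'etale cohomology.

\begin{sit}\label{etale}
Let $\ell$ be a prime invertible on $S$ and $\F:=\mathbb Z/\ell$. All schemes below are separated and of finite type over $S$, hence excellent. On such a scheme $Y$, let $\pD^{\ge a}(Y)$ consist of the $\cK\in D^b_c(Y,\F)$ with $H^i(i_y^!\cK)=0$ for all $y\in Y$ and $i<a-\delta(y)$. This is the usual half of the middle perverse $t$-structure \cite{BBD,Ga}. By Gabber's theorems on finiteness, purity and duality \cite[Exp.~XIII, XVI, XVII]{ILO}, the six operations are available on $D^b_c$, and the duals of the objects of $\pD^{\ge a}$ are the complexes whose $i$-th cohomology sheaf has support of $\delta$-dimension $\le-a-i$ for all $i$. We use the following facts.
\begin{enumerate}[(F1)]
\item If $Y$ is regular and irreducible, then $\F\in\pD^{\ge\delta(Y)}(Y)$.
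\item If $u$ is smooth of relative dimension $e$, then $u^*$ maps $\pD^{\ge a}$ into $\pD^{\ge a+e}$. For an open immersion $u$ the functor $Ru_*$ preserves $\pD^{\ge a}$, and so does $u^!$ for a closed immersion $u$.
\item An object of $\pD^{\ge a}(Y)$ has no cohomology sheaves in degrees $<a-\delta(Y)$.
\item If $u$ is an affine morphism, then $Ru_!$ preserves $\pD^{\ge a}$.
\end{enumerate}
Here (F1) is absolute purity, and (F2), (F3) are formal. Fact (F4) is the dual of Gabber's affine Lefschetz theorem \cite[Exp.~XV, Th\'eor\`eme 1.1.2]{ILO}. That theorem states that $\delta(\operatorname{supp}R^iu_*\cF)\le\delta(\operatorname{supp}\cF)-i$ for $u$ affine and $\cF$ a constructible sheaf. Over a field it is due to Artin.
\end{sit}

\begin{lem}\label{vanish}
If $\omega:W\to S$ is admissible and $\cK\in\pD^{\ge a}(W)$, then
$$H^i(U,R\omega_!\cK)=0\qquad\text{for } i<a-\dim\Sigma-1.$$
\end{lem}

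\begin{proof}
By (F4), $\cG:=R\omega_!\cK$ lies in $\pD^{\ge a}(S)$. By (F2) and (F3) it follows that $H^i_\Sigma(S,\cG)=0$ for $i<a-\dim\Sigma$. Moreover $H^i(S,\cG)=0$ for $i<a$. In case (P) this is (F4) for $W\to\Spec K$. In case (L) it holds for all $i$, because $B$ is henselian and $\cG$ restricts to zero on the closed point. Now use the exact sequence $H^i(S,\cG)\to H^i(U,\cG)\to H^{i+1}_\Sigma(S,\cG)$.
\end{proof}

Both theorems will follow from the next proposition. For an open subset $V$ of a scheme, $\F_V$ denotes the extension by zero of the constant sheaf on $V$.

\begin{pro}\label{key}
Let $G$ be a normal integral scheme, proper over $U$, with $G^\circ\ne\emptyset$. Let $Z\subseteq G$ be closed and $V:=G\setminus Z$. Let $p:P\to G$ be smooth of relative dimension $e$, and assume:
\begin{enumerate}[\rm(a)]
\item there is an $S$-morphism $\rho:P\to W$ with $W$ admissible, and the morphism $P^\circ\to U^\circ$ is affine;
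\item $R^ip_!\F=0$ for $i<q$, and $R^qp_!\F$ is a Tate twist of $\F_V$.
\end{enumerate}
Then $Z$ satisfies $(\mathrm C_b)$ with $b=\delta(G)-\dim\Sigma-(q-e+1)$.
\end{pro}

\begin{proof}
Let $\cK$ be the derived direct image of $\F$ from the regular locus of $G$. It has no cohomology in negative degrees, and its cohomology sheaf in degree $0$ is $\F$ because $G$ is normal. After a Tate twist of $\cK$, the projection formula and (b) show that
$$\cG:=Rp_!\,p^*\cK\cong Rp_!\F\otimes\cK$$
has no cohomology in degrees $<q$ and has cohomology sheaf $\F_V$ in degree $q$. By (F1) and (F2), $p^*\cK\in\pD^{\ge a}(P)$ with $a:=\delta(G)+e$.

Write $\omega:W\to S$ and $j:W^\circ\to W$ for the natural maps, and put $\cF:=R\rho_!\,p^*\cK$. The morphism $P^\circ\to W^\circ$ is affine, since $P^\circ\to U^\circ$ is affine and $W^\circ\to U^\circ$ is separated. By (F4) and (F2) we get $Rj_*j^*\cF\in\pD^{\ge a}(W)$. The adjunction map $R\omega_!\cF\to R\omega_!Rj_*j^*\cF$ is an isomorphism over $U^\circ$. Hence the restriction map
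$$H^i(U,R\omega_!\cF)\longrightarrow H^i(U^\circ,R\omega_!\cF)$$
factors through $H^i(U,R\omega_!Rj_*j^*\cF)$. By Lemma \ref{vanish} it is zero for $i<a-\dim\Sigma-1=q+b$. Since $G$ is proper over $U$, this map is the restriction $H^i(G,\cG)\to H^i(G^\circ,\cG)$.

For $i=0,1$ the edge map $H^i(G^\circ,\F_V)\to H^{q+i}(G^\circ,\cG)$ of the hypercohomology spectral sequence is injective. We conclude that
$$H^i(G,\F_V)\longrightarrow H^i(G^\circ,\F_V)\quad\text{is zero if } i\in\{0,1\}\text{ and } i<b.\leqno(*)$$
If $Z$ is empty, the section $1$ contradicts $(*)$ for $i=0$. So $Z\ne\emptyset$ if $b\ge1$.

Let $b\ge2$ and $\sigma\in H^0(Z,\F)$. By $(*)$ the coboundary of $\sigma$ in $H^1(G,\F_V)$ vanishes on $G^\circ$. Therefore $\sigma|_{Z^\circ}$ extends to a locally constant function on the irreducible scheme $G^\circ$, and so is constant. As $\sigma$ is arbitrary, $Z^\circ$ meets at most one connected component of $Z$.
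\end{proof}

To verify (b) we need two standard computations.

\begin{lem}\label{fibres}
{\rm(1)} Let $\cJ$ be a vector bundle of positive rank on $V$. Let $P\to\cJ\setminus0$ be a composition of affine space bundles of total relative dimension $w$, and let $p:P\to V$ be the projection. Then $R^ip_!\F=0$ for $i\le2w$ and $R^{2w+1}p_!\F\cong\F(-w)$.

{\rm(2)} Over an algebraically closed field of characteristic $\ne2$, consider for $s\ge1$ the variety $\Omega_s:=\{v_1^2+\dots+v_s^2\ne0\}\subseteq\A^s$. Then $H^i_c(\Omega_s,\mathbb Z/2)$ is zero for $i<s$ and is $\mathbb Z/2$ for $i=s$.
\end{lem}

\begin{proof}
(1) An affine space bundle of relative dimension $w$ has compactly supported direct image $\F(-w)[-2w]$, so we may assume $P=\cJ\setminus0$. The direct image from $\cJ$ vanishes in degrees $\le1$, and the claim follows from the exact sequence for the zero section.

(2) Over $\mathbb Z[1/2]$ the scheme $\Omega_s$ is the complement of a relative normal crossings divisor in a $\PP^1$-bundle over $\PP^{s-1}$. The divisor consists of two disjoint sections and the preimage of the smooth quadric. By smooth and proper base change we may thus work over $\mathbb C$. There $\Omega_s=(\{\sum v_i^2=1\}\times\mathbb C^*)/\pm1$ has the homotopy type of $(S^{s-1}\times S^1)/\pm1$, a closed connected manifold of real dimension $s$. Now use Poincar\'e duality $H^i_c(\Omega_s,\mathbb Z/2)\cong H_{2s-i}(\Omega_s,\mathbb Z/2)$.
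\end{proof}

\begin{proof}[Proof of Theorem \ref{geomcone}]
The case $r=0$ is trivial, so let $r\ge1$. The section $f':=(f,0)$ of $\cH':=\cH\oplus\cO_X$ is positive. In the projective bundle of lines in $\cH'$ consider the closure of $C$, which parametrizes the lines in $C\times\A^1$. Let $G$ be its normalization, with tautological line bundle $\cO(-1)\subseteq\cH'_G$. Then $\delta(G)=\delta(C)$ and $G^\circ\neq\emptyset$.

Let $Z\subseteq G$ be the closed set where $f'$ lies in $\cO(-1)$. Its image in $X$ is $f^{-1}(C)$, because $f(x)\in C$ if and only if $(f(x),0)$ lies on some line in the fibre of $C\times\A^1$ over $x$. So it suffices to prove $(\mathrm C_b)$ for $Z$.

We apply Proposition \ref{key} to
$$P:=\{\phi\in\cH'^\vee_G\mid\phi(f')=1,\ \phi|_{\cO(-1)}\ne0\}.$$
This is an open subset of $G\times_XT(f')$, so it is smooth over $G$ of relative dimension $e=r$, and it maps to an admissible scheme. The scheme $G\times_XT(f')$ is projective over $T(f')$, and $P$ is the nonvanishing locus of a section of the relatively ample bundle $\cO(1)$. Hence $P\to T(f')$ is affine. The morphisms $T(f')\to X$ and $X^\circ\to U^\circ$ are affine as well, which proves (a).

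Over $V=G\setminus Z$, the section $f'$ and the line $\cO(-1)$ are linearly independent. So $\phi\mapsto\phi|_{\cO(-1)}$ makes $P|_V$ an affine space bundle of relative dimension $r-1$ over $\cO(1)\setminus0$. Over a point of $Z$ the fibre of $P$ is empty or an affine $r$-space, and it has no compactly supported cohomology in degrees $<2r$. By Lemma \ref{fibres}(1), condition (b) holds with $q=2r-1$. As $q-e+1=r$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geomrank}]
We may replace $X$ by its normalization and take $G=X$ in Proposition \ref{key}. Let $Z$ be the locus where the rank is $<k$, so that $f$ has constant rank $k$ on the reduced scheme $V$.

In case (a) let
$$P:=\{(v,\phi)\in\cM\oplus\cN^\vee\mid\phi(f(v))=1\}.$$
It is affine over $X$ and smooth of relative dimension $e=m+n-1$, and it maps to $T(f)$ by $(v,\phi)\mapsto v\otimes\phi$. Thus \ref{key}(a) holds. Where $f$ has constant rank $s$ and image $\cJ$, the map $(v,\phi)\mapsto f(v)$ from $P$ to $\cJ\setminus0$ is a composition of affine space bundles of relative dimensions $n-1$ and $m-s$. (For $s=0$ both sides are empty.) We apply Lemma \ref{fibres}(1) over $V$ and over the points of $Z$. This gives \ref{key}(b) with $q=2(m+n-k)-1$, and then $q-e+1=m+n-2k+1$.

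Case (c) follows from (a) with $\cN=\cHom(\cM,\cL)$, since the image of $f$ in $\cHom(\cM,\cN)$ is positive.

In case (b) we take $\ell=2$ and
$$P:=\{v\in\cM\mid f(v,v)\ne0\}.$$
It is affine over $X$ and smooth of relative dimension $e=m$. It maps to $T(f)$ by $v\mapsto v^2\otimes f(v,v)^{-1}$, so \ref{key}(a) holds. At a point of rank $s$ its geometric fibre is $\A^{m-s}\times\Omega_s$, or is empty if $s=0$. By Lemma \ref{fibres}(2) this fibre has no compactly supported cohomology below degree $2m-s$. Put $q:=2m-k$. Then $R^ip_!\F=0$ for $i<q$, and $R^qp_!\F$ vanishes on $Z$. \'Etale locally on $V$ the form is $v_1^2+\dots+v_k^2$, so $R^qp_!\F$ is locally constant of rank one there. It is then constant on $V$, because $\F=\mathbb Z/2$ has no nontrivial automorphism. Thus \ref{key}(b) holds, and $q-e+1=m-k+1$.
\end{proof}

\section{Dimension and connectedness of degeneracy loci}

\subsection{Maps of modules}
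We treat general, symmetric and alternating maps together.

\begin{sit}\label{types}
Let $M,N,L$ be finite modules over the noetherian local ring $(A,\fm)$, and let $f\in H$, with $H$ as in the following table.
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|c|c|l}
\text{type}&H&c(t)&\text{range of }t\\ \hline
\text{general}&\Hom(M,N)&(m-t)(n-t)&0\le t\le\min\{m,n\}\\
\text{symmetric}&\Hom(\Sy^2M,L)&\binom{m-t+1}{2}&0\le t\le m\\
\text{alternating}&\Hom(\Lambda^2M,L)&\binom{m-t}{2}&0\le t\le m,\ t\text{ even}
\end{array}
$$
In the last two types we put $N:=\Hom(M,L)$ and view $f$ as a map $M\to N$. As in \cite[4.1]{FU}, the ideal $I_{t+1}(f)$ is generated by the determinants $\det(\varphi_i(f(u_j)))$ with $u_0,\dots,u_t\in M$ and $\varphi_0,\dots,\varphi_t\in N^\vee$, and $D_t(f):=V(I_{t+1}(f))$.

A prime $\fp$ is called \emph{good} if $M_\fp,N_\fp$ are free of ranks $m,n$ (general type), or if $M_\fp,L_\fp$ are free of ranks $m,1$ (other types). Over any field, the matrices of the given type and of rank $\le t$ form a geometrically irreducible cone of codimension $c(t)$, see \cite[Lemma 4.3]{FU}.
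\end{sit}

In view of Remark \ref{basic}(2), the next result contains \cite[Theorems 4.2, 4.4 and 4.7--4.10]{FU}. It answers the question in \cite[Remark 4.6(1)]{FU}.

\begin{thm}\label{main}
Let $f\in H$ be ample, let $t$ be in the range of \ref{types}, and set $\tau:=c(t)$.
\begin{enumerate}[\rm(1)]
\item For every good prime $\fq$ we have $\dim D_t(f)\cap V(\fq)\ge\dim A/\fq-\tau$.
\item Let $\hat A$ be connected in dimension $d$, and let $\fa\subseteq\fm$ be an ideal such that all primes outside $V(\fa)$ are good. Then {\rm(1)}--{\rm(3)} of Theorem \ref{conecon} hold for $Z=V(I_{t+1}(f)\hat A)$. In particular, if all primes $\ne\fm$ are good, then $D_t(f)$ is connected in dimension $d-\tau$.
\end{enumerate}
\end{thm}

\begin{proof}
We use the generic determinantal ideal of \cite{FU}. Put $E:=H^\vee$, and define $\epsilon:M\otimes N^\vee\to E$ by $\epsilon(u\otimes\varphi)(h)=\varphi(h(u))$. Let $I\subseteq\Sy(E)$ be generated by the determinants $\det(\epsilon(u_j\otimes\varphi_i))$ of size $t+1$. The image of $f$ in $E^\vee$ is ample, and $I(f)=I_{t+1}(f)$. At a good prime $\fp$, the fibre $C(\fp)$ is the cone of matrices of the given type of rank $\le t$. Hence Theorems \ref{conedim} and \ref{conecon} apply.
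\end{proof}

\subsection{Maps of bounded rank}
We now take the generic rank into account. For the general type, the following theorem answers the question in \cite[Remark 4.6(2)]{FU}.

\begin{thm}\label{refined}
Let $f\in H$ be ample, let $t\le k$ be in the range of \ref{types}, and set $\tau:=c(t)-c(k)$. In the symmetric and alternating types assume that $L$ is free of rank one at all primes $\ne\fm$. In the symmetric type assume also that $2$ is a unit in $A$.
\begin{enumerate}[\rm(1)]
\item For every good prime $\fq\supseteq I_{k+1}(f)$ we have $\dim D_t(f)\cap V(\fq)\ge\dim A/\fq-\tau$.
\item Let $I_{k+1}(f)=0$, and let $d$ and $\fa$ be as in Theorem \ref{main}{\rm(2)}. Then {\rm(1)} and {\rm(2)} of Theorem \ref{conecon} hold for $Z=V(I_{t+1}(f)\hat A)$. In particular, if all primes $\ne\fm$ are good, then $D_t(f)$ is connected in dimension $d-\tau$.
\end{enumerate}
\end{thm}

\begin{proof}
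For $j>0$ in the range, let $j'$ be its predecessor in the range, that is, $j-2$ in the alternating type and $j-1$ otherwise. Then $\tau_j:=c(j')-c(j)$ is the number that Theorem \ref{geomrank} attaches to the rank $j$. Moreover, a map of vector bundles of the given type has rank $<j$ exactly where it has rank $\le j'$.

(1) Choose $B$ and $S$ as in the proof of Theorem \ref{conedim}. We may assume $\dim B>0$. We first construct a projective birational morphism $\pi:X\to S\setminus\{\fn\}$, with $X$ integral, and a positive map $\tilde f$ of vector bundles on $X$. It will be of the same type as $f$, will agree with $f$ at the generic point, and will have the property that
$$\text{the locus }\tilde D_t\text{ where $\tilde f$ has rank $\le t$ maps into } D_t(f).\leqno(**)$$

In the general type let $X$ be the Nash transform for $M$ and $N^\vee$, with locally free quotients $\cM$ and $\cN^\vee$. Apply Proposition \ref{posloc} with $E=M\otimes N^\vee$ and $\cE=\cM\otimes\cN^\vee$ to obtain $\tilde f:\cM\to\cN$. The generators of $I_{t+1}(f)$ pull back to $(t+1)$-minors of $\tilde f$, which gives $(**)$.

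In the other types put $M_1:=\Hom(N,L)$, and let $u\mapsto\bar u$ be the evaluation map $M\to M_1$. It is an isomorphism at $\fq$. Each $h\in H$ defines a bilinear map
$$h_1:M_1\times M_1\to L,\qquad h_1(\alpha,\beta):=\alpha(\beta\circ h),$$
which depends linearly on $h$ and satisfies $h_1(\alpha,\bar u)=\pm\alpha(h(u))$. Let $X$ be the Nash transform for $M_1$, with quotient $\cM$, and let $\cL$ be the line bundle $L\otimes\cO_X$. Apply Proposition \ref{posloc} with $E=M_1\otimes M_1\otimes L^\vee$ and with $\cE=\Sy^2\cM\otimes\cL^\vee$ or $\cE=\Lambda^2\cM\otimes\cL^\vee$. This gives $\tilde f$. At a prime $\ne\fm$, a trivialization of $L$ identifies $N^\vee$ with $M_1$. The generators of $I_{t+1}(f)$ then become $\pm\det(f_1(\alpha_i,\bar u_j))$, and $(**)$ follows again.

Let $d_j$ be the dimension of the closed subset $\pi(\tilde D_j)\cup\{\fn\}$ of $S$. As $\tilde D_k=X$, we have $d_k=\dim A/\fq$. By $(**)$ it is enough to show that $d_{j'}\ge d_j-\tau_j$. Put $\Sigma:=\pi(\tilde D_{j'})\cup\{\fn\}$, and choose $y\in\pi(\tilde D_j)\cup\{\fn\}$ with $\delta(y)=d_j$. If $y\in\Sigma$ we are done. Otherwise let $x$ be a closed point of the fibre of $\tilde D_j$ over $y$, and let $X'$ be its closure in $\pi^{-1}(S\setminus\Sigma)$. Then $\delta(X')=d_j$, and $X'$ is finite over an open neighbourhood $U^\circ$ of $y$. On $X'$ the map $\tilde f$ has constant rank $j$. Theorem \ref{geomrank} therefore gives $d_j-\dim\Sigma-\tau_j\le0$, as claimed.

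(2) As in the proof of Theorem \ref{conecon}, the assertion for $\fa=\fm$ follows from (1) and from the assertion for $\dim\Sigma_0<d-\tau$. To prove the latter, let $S:=\Spec\hat A$, and let $Y_j$ be the closure of $V(I_{j+1}(f)\hat A)\setminus\Sigma_0$. We show by descending induction on $j$, for $t\le j\le k$, that $Y_j$ is connected in dimension $d-c(j)+c(k)$.

We have $Y_k=S$, since no component of $S$ lies in $\Sigma_0$. For the step from $j$ to $j'$, let $\Sigma\supseteq\Sigma_0$ be closed and let $Y'\subseteq Y_j$ be integral, closed, and not contained in $\Sigma$. On $X:=Y'\setminus\Sigma$ the element $f$ induces a map of vector bundles of rank $\le j$. This map is positive by Proposition \ref{posloc}, applied with $E=H^\vee$. Theorem \ref{geomrank} with $U^\circ=U$ now verifies the hypothesis of Lemma \ref{glue} for $Y=Y_j$, $D=V(I_{j'+1}(f)\hat A)$ and $\tau_j$. The lemma gives the claim for $j'$.
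\end{proof}

The conjecture in \cite[Problem 1]{EHU} is a consequence.

\begin{cor}\label{ehu}
Let $R$ be a noetherian ring in which $2$ is a unit, and let $\varphi$ be a symmetric $m\times m$ matrix over $R$ with $I_{k+1}(\varphi)=0$, where $k\le m$. For $0\le t<k$, every minimal prime of $I_{t+1}(\varphi)$ has height at most
$$\binom{m-t+1}{2}-\binom{m-k+1}{2}.$$
\end{cor}

\begin{proof}
Let $(A,\fm)$ be the localization of $R$ at such a prime. As $2$ is a unit, $\varphi$ is congruent over $A$ to the direct sum of an invertible diagonal matrix, say of size $s$, and a symmetric matrix $\varphi'$ with entries in $\fm$. Here $s\le t$, and $I_{j+1}(\varphi)=I_{j+1-s}(\varphi')$ for $j\ge s$. The asserted bound $\tau$ does not change when $s$ is subtracted from $m$, $k$ and $t$, so we may assume $\varphi=\varphi'$. Then $\varphi$ is ample, and Theorem \ref{refined}(1) gives $0=\dim D_t(\varphi)\ge\dim A-\tau$.
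\end{proof}

\subsection{Further results}
We finish with the projective case.

\begin{thm}\label{proj}
Let $X$ be a projective scheme over a field, $\cH$ an ample vector bundle of rank $r$ on $X$, and $f\in H^0(X,\cH)$. Let $C\subseteq\cH$ be an irreducible cone with $\dim C\ge r$. Then $\dim f^{-1}(C)\ge\dim C-r$. If $\dim C>r$, then $f^{-1}(C)$ is connected in dimension $\dim C-r-1$, and in particular it is connected.
\end{thm}

\begin{proof}
Take $S:=X$, and for a closed subset $\Sigma$ put $U^\circ=U=X\setminus\Sigma$. If $C$ lies over $\Sigma$, then $b:=\dim C-\dim\Sigma-r\le0$. Otherwise Proposition \ref{posproj} and Theorem \ref{geomcone} apply to $C|_U$. In either case $f^{-1}(C)\setminus\Sigma$ satisfies $(\mathrm C_b)$. The choice $\Sigma=f^{-1}(C)$ gives the first assertion, and the sets $\Sigma$ of dimension $\le\dim C-r-2$ give the second.
\end{proof}

\begin{cor}\label{projdeg}
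Let $X$ be a projective scheme over a field $K$, and let $\cM,\cN,\cL$ be vector bundles on $X$ of ranks $m,n,1$. Let $\cH$ be one of $\cHom(\cM,\cN)$, $\cHom(\Sy^2\cM,\cL)$ and $\cHom(\Lambda^2\cM,\cL)$. Assume that $\cH$ is ample, and let $f\in H^0(X,\cH)$. For $t$ in the range of \ref{types} and $\tau:=c(t)$ the following hold.
\begin{enumerate}[\rm(1)]
\item If $\dim X\ge\tau$, then $\dim D_t(f)\ge\dim X-\tau$.
\item If $X$ is connected in dimension $d\ge\tau$, then $D_t(f)$ is connected in dimension $d-\tau$.
\end{enumerate}
If $f$ has rank $\le k$ everywhere, with $k\ge t$ in the range, and if $\operatorname{char}K\ne2$ in the symmetric type, then the same holds with $\tau:=c(t)-c(k)$.
\end{cor}

\begin{proof}
Over an irreducible closed subset $Y'\subseteq X$, the maps of rank $\le t$ form an irreducible cone of codimension $c(t)$ in $\cH|_{Y'}$. So (1) follows from Theorem \ref{proj}, and (2) follows from Theorem \ref{proj} and Lemma \ref{glue} with $\Sigma_0=\emptyset$.

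For the last statement we descend from $D_k(f)=X$ one step at a time, with the notation $j'$, $\tau_j$ from the proof of Theorem \ref{refined}. By Proposition \ref{posproj}, Theorem \ref{geomrank} applies to $Y'\setminus\Sigma$ for every integral closed $Y'\subseteq D_j(f)$ not contained in $\Sigma$. Taking $\Sigma=D_{j'}(f)$ gives $\dim D_{j'}(f)\ge\dim D_j(f)-\tau_j$, and Lemma \ref{glue} gives the corresponding step for connectedness.
\end{proof}

\begin{rem}
(1) Let $X$ be irreducible of dimension $>\binom{m-t+1}{2}$. Corollary \ref{projdeg} then shows that a symmetric degeneracy locus $D_t(f)$ is connected, for odd as well as even $t$ and in every characteristic. This is the conjecture of Fulton and Lazarsfeld. The unrefined statements for the general type and for even $t$ recover results of \cite{FL1,Tu,Lo}. Over $\mathbb C$ the refined bounds in (1) recover results of \cite{La,IL,Gr1,Gr2}.

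(2) The dimension bounds in Theorems \ref{main} and \ref{refined} are attained by the generic matrix of each type, taken modulo its $(k+1)$-minors in the refined case. The hypothesis on $2$ in Theorem \ref{refined} and Corollary \ref{ehu} cannot be dropped. As noted in \cite{EHU}, the generic alternating $3\times3$ matrix in characteristic $2$ is symmetric of rank $2$, and its $2$-minors generate an ideal of height $3$.

(3) Example \ref{example} shows that $D_t(f)$ itself need not be connected in the expected dimension when the modules have non-isolated singularities. We have not decided whether part (3) of Theorem \ref{conecon} also holds with the refined bound, or whether the hypothesis on $L$ in Theorem \ref{refined} is needed.
\end{rem}

\end{document}
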